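# The Hopf Map on the 3-Sphere and Ward's Conjecture for the Faddeev–Skyrme Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Faddeev–Skyrme energy of maps from a 3-sphere of radius $R$ to the 2-sphere is considered. Up to isometries, the Hopf map is shown to be the only minimizer among maps of nonzero Hopf invariant for every $R\leqslant\sqrt2$. This is the whole range in which it is stable. The result is obtained from a sharp inequality between the $L^1$ norm, the $L^2$ norm and the helicity of a divergence-free field.

## 1 Introduction

The purpose of this paper is to determine exactly when the Hopf map is the ground state of the Faddeev–Skyrme model on the 3-sphere. After rescaling the domain of radius $R$ to unit size, the energy of $\Phi:S^3\to S^2$ reads, in Ward's normalization [14],

$$E_R(\Phi)=\frac1{16}\Big\langle R\,|d\Phi|^2+\frac1{2R}\,|\Phi^*\omega_{S^2}|^2\Big\rangle ,$$

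where $\langle\cdot\rangle$ is the mean over $S^3$. The Hopf map $\Phi_0$ has $|d\Phi_0|^2=8$ and $|\Phi_0^*\omega_{S^2}|=4$. Its composition with a conformal map of rapidity $\xi$ has energy

$$\frac{R}{1+\cosh\xi}+\frac{\cosh\xi}{2R}.\tag{1.1}$$

Hence $\Phi_0$ is unstable for $R>\sqrt2$, as Ward observed. The conjecture that goes back to his paper is that $\Phi_0$ is the absolute minimizer whenever it is stable.

Linear stability for $R\leqslant\sqrt2$ was proved by Speight and Svensson [11], and local minimality for $R<\sqrt2$ by Isobe [6]. The quartic term alone was treated in [12]. Global minimality was first obtained by Guerra, Lamy and Zemas [3], and their range was extended by Wang and Zhang [13] by means of a sharp curl-Sobolev inequality. These two papers use the functional $\int|d\Phi|^2+\varrho^{-2}|\Phi^*\omega_{S^2}|^2$ and cover $\varrho\leqslant1$ and $\varrho\leqslant\sqrt2$ respectively. They quote $\sqrt2$ as the stability threshold for $\varrho$. However, their functional is proportional to $E_R$ with $\varrho=\sqrt2\,R$, so that the threshold of [11, 14] and of (1.1) is $\varrho=2$. The range established so far is thus $R\leqslant1$.

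The remaining interval $1<R\leqslant\sqrt2$ is settled here.

**Theorem.** *Let $0<R\leqslant\sqrt2$, and let $\Phi\in W^{1,2}(S^3,S^2)$ have finite energy and nonzero Hopf invariant. Then $E_R(\Phi)\geqslant\frac12(R+1/R)$, with equality only if $\Phi$ is the Hopf map composed with an isometry of $S^3$.*

Following Rivière [9] and [3, 6], the problem will first be relaxed to divergence-free fields. The helicity will then be bounded by a Riesz energy of the modulus of the field. The argument for this bound is modelled on those of Hijazi, Montiel and Zhang for the Dirac operator [4, 5]; see also the Reilly formula of Raulot and Savo [8]. The bound confines any competitor of the Hopf field to a small region of parameters, which will be excluded by comparison with explicit fields. This last step includes the evaluation of algebraic expressions at the vertices of fifteen quadrilaterals.

The paper is arranged as follows.

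- Section 2: spectrum of the curl, relaxed inequality.
- Section 3: helicity and Riesz energy.
- Section 4: constraints on a competitor.
- Section 5: hedgehog fields, comparison inequality.
- Section 6: exclusion of all competitors.

## 2 The relaxed problem

In this section the theorem is reduced to an inequality for vector fields, and some facts on the curl operator are collected.

### 2.1 The spectrum of the curl

Let $S^3$ be the group of unit quaternions $q=q_0+\mathbf q=\cos\theta+\hat q\sin\theta$. A vector field $qB(q)$ is identified with the function $B:S^3\to\operatorname{Im}\mathbb H=\mathbb R^3$. The orientation is such that constants satisfy $\operatorname{curl}B=2B$, and $\|f\|^2=\langle|f|^2\rangle$.

The divergence-free fields decompose into eigenspaces $\mathcal E_\lambda$ of the curl, with $\lambda=\pm2,\pm3,\dots$ (see [3]). For $\lambda>0$, the elements of $\mathcal E_\lambda$ are the triples of coefficients of closed self-dual 2-forms on $\mathbb R^4$ that are homogeneous of degree $\lambda-2$. They carry the representation $(\frac\lambda2,\frac\lambda2-1)$ of $SO(4)$. The map $q\mapsto\bar q$ exchanges $\mathcal E_\lambda$ and $\mathcal E_{-\lambda}$. The constants form $\mathcal E_2$, and the linear functions form the sum of $\mathcal E_3$ and a space of gradients.

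Let $B_\lambda$ be the components of $B$, and put

$$p_\lambda=\|B_\lambda\|^2,\qquad\rho=|B|,\qquad x=\langle\rho\rangle,\qquad y=\|B\|^2,\qquad h=\sum_\lambda\frac2\lambda\,p_\lambda .$$

The quantity $h$ is the normalized helicity. One has $h\leqslant y$, with equality only on $\mathcal E_2$.

### 2.2 The inequality

The rest of the paper is devoted to the following statement on divergence-free fields in $L^2$:

$$h=1\quad\Longrightarrow\quad 2x+y\geqslant3,\ \text{ with equality only if }B\in\mathcal E_2.\tag{2.1}$$

Let us see that it implies the theorem. For $\Phi$ of finite energy, the field $B$ dual to $\frac14\Phi^*\omega_{S^2}$ is divergence-free, and $h$ is the Hopf invariant, which is an integer [1, 3]. After a reflection, $h\geqslant1$. Since $|d\Phi|^2\geqslant8\rho$,

$$E_R(\Phi)\geqslant\frac R4(2x+y)+\Big(\frac1{2R}-\frac R4\Big)y .$$

Applying (2.1) to $B/\sqrt h$ and using $y\geqslant1$ gives the lower bound. Equality forces $h=y=1$ and $\langle|d\Phi|^2\rangle=8$. Then $\Phi$ has the energy of $\Phi_0$ for every radius. It is therefore a rotated Hopf map, by the uniqueness theorem of [3] for $\varrho\leqslant1$.

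### 2.3 The space $\mathcal E_3$

A divergence-free field is orthogonal to the gradients of linear functions, so the quaternion $\langle qB\rangle$ vanishes. Write the singular value decomposition $\langle B\otimes q\rangle=\sum_{i=1}^3\sigma_i\,n_i\otimes q_i'$. Then $\sum\sigma_iq_i'n_i=0$, and the $\sigma_i$ obey the triangle inequalities. Since $p_3=4\sum\sigma_i^2$ and $\sum\sigma_i\leqslant x$, one obtains

$$p_3\leqslant2x^2.\tag{2.2}$$

The triangle inequalities also give $\sigma_i^2\leqslant\frac23\sum\sigma_j^2$ and $\sum\sigma_i^4\leqslant\frac12(\sum\sigma_i^2)^2$. For $L\in\mathcal E_3$ with $\|L\|=1$, this means that

$$|L|^2=1+Y\leqslant\tfrac83,\qquad\|Y\|^2\leqslant\tfrac13,\tag{2.3}$$

where $Y$ is a spherical harmonic of degree 2.

## 3 Helicity and Riesz energy

In this section it is shown that

$$h\leqslant\sum_{k\geqslant0}\frac{\|\rho_k\|^2}{k+1},\tag{3.1}$$

where $f_k$ denotes the component of degree $k$ of a function $f$. Bounds of this type with a larger constant were used by Freedman and He [2]. Combined with Lieb's inequality [7], (3.1) gives back the three-dimensional inequality of [13].

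Let $\Lambda f=\sum(k+1)f_k$. The inverse of $\Lambda$ has the positive kernel $|q-q'|^{-2}$.

### 3.1 Fields of one chirality

Let $\alpha>0$ be smooth on $S^3$, with harmonic extension $\varphi$ to the unit ball. Let $X$ be a smooth field in $\bigoplus_{\lambda>0}\mathcal E_\lambda$, with harmonic extension $f$.

Closed self-dual forms satisfy the refined Kato inequality $|\nabla f|^2\geqslant\frac32|\nabla|f||^2$ [10]. Hence $g=(|f|^2+\varepsilon)^{1/4}$ is subharmonic, and $\operatorname{div}\big(\varphi^2\nabla(g/\varphi)^4\big)\geqslant0$. On the boundary, the normal derivatives of $f$ and $\varphi$ are $\operatorname{curl}X-2X$ and $\Lambda\alpha-\alpha$. Integrating over the ball and letting $\varepsilon\to0$, one finds

$$\langle\alpha^{-2}X\cdot\operatorname{curl}X\rangle\geqslant2\langle\alpha^{-3}(\Lambda\alpha)|X|^2\rangle.\tag{3.2}$$

For fields in $\bigoplus_{\lambda<0}\mathcal E_\lambda$, the same holds with $-\operatorname{curl}$ in place of $\operatorname{curl}$.

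### 3.2 General fields

By density, $B$ may be taken smooth. Put $\tilde\rho=(\rho^2+\varepsilon)^{1/2}$, $\alpha=\Lambda^{-1}\tilde\rho$ and $w=\tilde\rho/\alpha$. Choose $A$ with $\operatorname{curl}A=2B$ and $\operatorname{div}(\alpha A)=0$. Split $\alpha A=\alpha A_++\alpha A_-$ according to the sign of $\lambda$, and let $A'=A_+-A_-$.

For any field $X$ one has $(X/\alpha)\cdot\operatorname{curl}(X/\alpha)=\alpha^{-2}X\cdot\operatorname{curl}X$. Hence (3.2) yields

$$2\langle A'\cdot B\rangle=\langle A_+\cdot\operatorname{curl}A_+\rangle-\langle A_-\cdot\operatorname{curl}A_-\rangle\geqslant\langle w(|A|^2+|A'|^2)\rangle .$$

It follows that $\langle w|A|^2\rangle\leqslant\langle\rho^2/w\rangle$. Therefore

$$h=\langle A\cdot B\rangle\leqslant\langle\rho^2/w\rangle\leqslant\langle\tilde\rho\,\Lambda^{-1}\tilde\rho\rangle ,$$

and (3.1) follows as $\varepsilon\to0$.

## 4 Constraints on a competitor

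From now on it is supposed that $h=1$, $2x+y\leqslant3$ and $B\notin\mathcal E_2$. In this section the resulting bounds on $\rho$ and on the $p_\lambda$ are derived. Set

$$t=1-x,\qquad b=1-2t .$$

Since $1<y\leqslant1+2t$, one has $t>0$. Left translations do not affect the problem, so any point of $S^3$ may be taken as the pole $q=1$.

### 4.1 The modulus

Let $\|f\|_*^2=\sum_{k\geqslant2}\frac{k-1}{k+1}\|f_k\|^2$ and $m=|\langle\rho q\rangle|=\frac12\|\rho_1\|$. From (3.1) one gets

$$x^2-\|\rho\|_*^2\geqslant2-y\geqslant b,\qquad x^2+2m^2+\|\rho\|_*^2\geqslant1 .$$

Hence

$$\|\rho\|_*\leqslant t,\qquad m^2\geqslant tx.\tag{4.1}$$

Functions of $q_0$ will be called zonal, and will be expanded in the orthonormal Chebyshev polynomials $U_k(q_0)$. The norm dual to $\|\cdot\|_*$ has the weights $3,2,\frac53,\dots$.

Put the pole in the direction of $\langle\rho q\rangle$. Since $|q_0|=\frac4{3\pi}+\frac4{5\pi}U_2+\cdots$ is even and has norm $\frac12$,

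$$\sqrt{tx}\leqslant\langle\rho|q_0|\rangle\leqslant0.4245\,x+0.4505\,t .$$

This fails at $t=\frac14$ and at $t=\frac12$, and hence in between by concavity. Since $m\leqslant x$ forces $t\leqslant\frac12$, it follows that $t<\frac14$.

### 4.2 The spectral components

Define

$$\beta=\sqrt{p_2},\qquad r=\sqrt{p_3/6},\qquad P=\beta^2+2r^2-b,\qquad Q=\beta^2-1+4t .$$

With $d=1+2t-y\geqslant0$, the condition $h=1$ gives

$$P=d+\sum_{\lambda\neq2,3}\Big(1-\frac4\lambda\Big)p_\lambda,\qquad Q=2d+\sum_{\lambda\neq2,3}\Big(2-\frac6\lambda\Big)p_\lambda.\tag{4.2}$$

In particular $0\leqslant P\leqslant\frac35Q$ and $p_4\leqslant2Q$. Together with (2.2), this shows that

$$\beta^2\geqslant1-4t>0,\qquad\beta^2\geqslant\tfrac13(1-2t-2t^2).\tag{4.3}$$

Write $B_2=\beta e$, with $e$ a unit vector. For $0<a<1$, the field $(1-a\bar q)e(1-aq)$ has length

$$D=1+a^2-2aq_0 .$$

It is the sum of $e$, of a gradient, and of $a^2\bar qeq\in\mathcal E_{-2}$. Pair it with $B$, taking $a^2=t/x$ and the pole of Section 4.1. By (4.1),

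$$\Delta:=\beta-b\leqslant\frac tx\sqrt{p_{-2}}.\tag{4.4}$$

One has $5p_{-2}\leqslant Q=4t^2+2b\Delta+\Delta^2$. Since $1.41^2(5x^2-t^2)>4+2.82\,b$ for $t\leqslant\frac14$, it follows that

$$\Delta\leqslant1.41\,t^2.\tag{4.5}$$

## 5 Comparison with hedgehog fields

In this section the inequality $\langle B\cdot W\rangle\leqslant\langle\rho|W|\rangle$ is applied to a family of explicit fields $W$. Each is the sum of a symmetric field and of a term that controls the asymmetric part of $B_3$.

### 5.1 The symmetric fields

For a real function $\varpi(\theta)$ and a complex function $w(\theta)$, define the hedgehog field

$$[\varpi,w]=\varpi\,(\hat q\cdot e)\hat q+w\,e_\perp .$$

Here $e_\perp=e-(\hat q\cdot e)\hat q$, and $i$ acts on the plane $\hat q^\perp$ as $\hat q\times$. With $z=e^{i\theta}$, $\tau,\kappa\geqslant0$, $\tau^2\leqslant0.6$ and $\kappa<1$, consider

$$V=\Big[\varpi,\ \frac{1+\tau z}{1+\tau\bar z}(1-\kappa\bar z)^2\Big],\qquad\varpi=|1-\kappa z|^2=1+\kappa^2-2\kappa q_0 .$$

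Then $V=\varpi n$ with $|n|=1$.

Let $u=\langle q_0\,B\cdot e\rangle$. The space $\mathcal E_3$ contains a single line of hedgehog fields, and the component of $B_3$ along it has squared norm $6u^2$. The remainder is written $\sigma L$, where

$$\|L\|=1,\qquad\sigma^2=6(r^2-u^2).$$

The field $L$ is orthogonal to every hedgehog field. In particular, $L\cdot e$ is a linear function of $\mathbf q$ alone.

Put $s=\tau+\kappa$ and

$$V_0=1-\tau^2-2\kappa\tau+\frac{s^2\tau^2}3,\qquad V_1=2\tau-\frac{s^2\tau^3}3,\qquad C^2=s^4\Big(\frac{1-\tau^2}3+\frac{\tau^6}6\Big).$$

The components $V^{(\lambda)}$ of $V$ in $\mathcal E_\lambda$ are computed in Appendix A. They satisfy

$$\langle(B_2+B_3)\cdot V\rangle=V_0\beta+V_1u,\qquad\|V^{(4)}\|^2=\frac{s^4\tau^8}{180},\qquad\sum_{\lambda\neq2,3,4}\frac{\|V^{(\lambda)}\|^2}{1-4/\lambda}\leqslant C^2.\tag{5.1}$$

### 5.2 The choice of the pole

Given $a\in(0,1)$, choose the pole so as to minimize $\langle\rho D^2\rangle$. Comparison with the opposite pole, and the first variation, give

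$$\langle\rho q_0\rangle\geqslant0,\qquad\langle\rho D\,\mathbf q\rangle=0.\tag{5.2}$$

Write $\rho=\rho^z+\rho^n$, where $\rho^z$ is the zonal part. By (5.2),

$$|\langle\rho\mathbf q\rangle|^2=\frac{4a^2}{(1+a^2)^2}|\langle\rho q_0\mathbf q\rangle|^2\leqslant\frac{\|\rho_2^n\|^2}{24}\leqslant\frac{\|\rho^n\|_*^2}8 .$$

Thus $\|\rho^n\|^2\leqslant\frac72\|\rho^n\|_*^2$. Moreover, for any $N\geqslant\|\rho^n\|_*^2$,

$$\langle\rho q_0\rangle\geqslant m_0:=\sqrt{tx-N/8}.$$

Consider now $\psi=\max(-q_0-\frac14,0)$. Elementary integration gives

$$\psi=0.106997-0.147181\,U_1+0.108352\,U_2+\cdots,\qquad\|\psi\|^2=0.046841,$$

to six decimals. Bounding the dual weights by 2 for $k\geqslant3$, one finds

$$0\leqslant\langle\rho\psi\rangle\leqslant0.1981\,\|\rho^z\|_*-\eta,\qquad\eta=0.2943\,m_0-0.107\,x.\tag{5.3}$$

The choice $N=t^2$ is always allowed. With it, $\eta$ is concave in $t$, and a check at the endpoints shows that on $[0.15,0.25]$

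$$\frac\eta{0.1981}\geqslant\frac{0.185\,t-0.021}{0.115}\geqslant\sqrt{t^2-0.021}.$$

Since $\|\rho^z\|_*^2+\|\rho^n\|_*^2\leqslant t^2$, we can and shall take

$$N=t^2\ \text{ for }t\leqslant0.15,\qquad N=0.021\ \text{ for }t\geqslant0.15 .$$

### 5.3 The asymmetric field

Let

$$T=(1-a\bar q)L(1-aq)=L-2a\operatorname{Im}(\bar qL)+a^2\bar qLq,\qquad|T|=D|L| .$$

The middle term does not contribute to $\langle B\cdot T\rangle$. Indeed, $\operatorname{Im}(\bar qL)=\sum_jL_j\nabla q_j$ with $L_j$ linear, so its divergence-free part is a Killing field. Its component in $\mathcal E_{-2}$ is determined by $\langle L\bar q\rangle$, which vanishes because $\langle qL\rangle=0$. Its component in $\mathcal E_2$ is orthogonal to $e$, because $L$ is orthogonal to hedgehog fields.

The field $\bar qLq$ has norm 1. Its divergence-free part lies in $\mathcal E_{-3}$, and it is orthogonal to hedgehog fields. Using (4.2) and (5.1), one obtains for $\varepsilon\geqslant0$

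$$\langle B\cdot(V+\varepsilon T)\rangle\geqslant V_0\beta+V_1u+\varepsilon\sigma-\sqrt{\big(C^2+\tfrac37a^4\varepsilon^2\big)P}-s^2\tau^4\sqrt{Q/90}.\tag{5.4}$$

On the other hand,

$$|V+\varepsilon T|\leqslant\varpi+\varepsilon\,T\cdot n+\frac{\varepsilon^2D^2|L|^2}{2\varpi}.\tag{5.5}$$

### 5.4 A lower bound for $u$

Take first $\tau=0$ and $\kappa=a\leqslant0.56$. Then $V$ is the field used in Section 4.2, and $T\cdot n=DL\cdot e$. By (5.2), this function is orthogonal to $\rho$. Let $b'=b+\epsilon$ be any upper bound for $(1+a^2)x-2am_0$. From (5.5) and (2.3),

$$\beta-a^2\sqrt{p_{-2}}+\varepsilon\big(\sigma-a^2\sqrt{p_{-3}}\big)\leqslant b'\big(1+\tfrac43\varepsilon^2\big).$$

Optimize in $\varepsilon$ and use $(X+X')^2\leqslant\frac{21}{20}X^2+21X'^2$. Since $3p_{-2}\leqslant P$ and $\frac73p_{-3}\leqslant P$,

$$\frac{\sigma^2}6\leqslant\frac{14}{15}b'\big(b'-\beta+a^2\sqrt{P/3}\big)+\frac P6 .$$

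Inserting this in $u^2=\frac12(b-\beta^2+P)-\frac16\sigma^2$ and minimizing over $P$ gives

$$u^2\geqslant tb-\frac{\Delta^2}2-\frac{b-14\epsilon}{15}\Delta-\frac{14}{15}\epsilon b'-0.218\,b'^2a^4.\tag{5.6}$$

The sign of $u$ will be read from

$$u\geqslant m_0-x+\beta,\tag{5.7}$$

which holds because $\rho-B\cdot e$ is nonnegative with mean $x-\beta$.

### 5.5 The comparison inequality

Suppose that $u>0$ and $V_1\geqslant0$, and let $\nu$, $G$, $E$ satisfy

$$\nu\geqslant\frac{V_1}{6(r+u)},\qquad G\geqslant\Big\langle\frac{\rho D^2|L|^2}\varpi\Big\rangle+\frac{a^4\sqrt Q}{3C},\qquad E\geqslant|\langle\rho\,T\cdot n\rangle|,\qquad2G\nu<1 .$$

Define

$$F=V_0\beta+V_1r-C\sqrt P-s^2\tau^4\sqrt{Q/90}-(1+\kappa^2)x+2\kappa m_0 .$$

One has $V_1(r-u)\leqslant\nu\sigma^2$. Since $P\leqslant\frac35Q$, the first square root in (5.4) is at most $C\sqrt P+\varepsilon^2a^4\sqrt Q/(6C)$. Hence (5.4) and (5.5) give

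$$F\leqslant\nu\sigma^2-\varepsilon(\sigma-E)+\tfrac12G\varepsilon^2 .$$

Taking $\varepsilon=\max(\sigma-E,0)/G$ and maximizing over $\sigma$, one arrives at

$$F\leqslant\ell:=\frac{\nu E^2}{1-2G\nu}.\tag{5.8}$$

Explicit values of $G$ and $E$ are obtained in Appendix B.

## 6 Exclusion of the competitors

In this section the parameters $\tau$, $\kappa$ and $a$ are chosen so that (5.8) fails. This will complete the proof of (2.1).

### 6.1 The range $t\leqslant0.1$

Take $\kappa=0$ and $\tau=a=s=r/\beta$. By (4.3) and (4.5), $\beta\geqslant0.7745$ and $-2.55t^2\leqslant\Delta\leqslant1.41t^2$. These bounds and $0\leqslant P\leqslant\frac35Q$ give $t\beta^2\leqslant r^2\leqslant t$, and so

$$t\leqslant s^2\leqslant\frac t{1-4t}\leqslant\frac16 .$$

One has

$$(1+a^2)x-2am_0-b=x\big(a-\sqrt{t/x}\big)^2+2a\big(\sqrt{tx}-m_0\big)\leqslant0.08\,t .$$

With $\epsilon=0.08\,t$, (5.6) gives $u^2\geqslant(0.8-0.011-0.075-0.04)t$, and (5.7) gives $u>0$. Thus $u\geqslant0.82\,r$, and one may take $\nu=0.237$.

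By Appendix B, one may also take $G=1.47$ and $E^2=0.0725\,s^4$. Therefore $\ell\leqslant0.057\,s^4$.

On the other hand, the choice $s=r/\beta$ turns $F$ into

$$F=\frac{\Delta^2-2t\Delta+P}{2\beta}+\beta s^4g^2-C\sqrt P-s^6\sqrt{Q/90},\qquad g^2=\frac{1-s^2}3 .$$

Here $g\geqslant0.527$ and $C\leqslant1.002\,gs^2$. By (4.4), $t\Delta/\beta\leqslant0.083\,s^2\sqrt P$. The last term is at most $0.006\,\beta s^4$, because $Q\leqslant0.063$. Minimizing over $P$, one finds

$$F\geqslant\beta s^4\Big(g^2-\tfrac12(1.002\,g+0.083)^2-0.006\Big)\geqslant0.085\,\beta s^4\geqslant0.065\,s^4 .$$

This contradicts (5.8).

### 6.2 The range $0.1\leqslant t<0.25$

This range is cut into six strips $t_1\leqslant t\leqslant t_2$, with the following data. The constants $G_0$ and $\Gamma_0$ enter the formulas of Appendix B.

| strip | $t_1$ | $t_2$ | $a$ | $G_0$ | $\Gamma_0$ | upper edge |
|---|---|---|---|---|---|---|
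| I | .100 | .125 | .35 | 1.26 | 0 | .815, .773 |
| II | .125 | .150 | .40 | 1.26 | 0 | .773, .732 |
| III | .150 | .175 | .44 | 1.25 | 0 | .732, .694 |
| IV | .175 | .200 | .48 | 1.20 | 2 | .694, .657 |
| V | .200 | .225 | .52 | 1.15 | 3 | .657, .622 |
| VI | .225 | .250 | .56 | 1.10 | 4 | .622, .589 |

An edge is a segment in the $(t,\beta)$ plane, specified by the values of $\beta$ at $t_1$ and $t_2$. Each strip is divided into cells by the successive lower edges listed in the next table. These cells cover all admissible $(t,\beta)$, because the upper bound (4.5) for $\beta$ is convex in $t$ and the lower bounds (4.3) are concave.

On each strip, $(1+a^2)x-2am_0-b$ is convex in $t$ and at most $0.004$ at the endpoints. With $\epsilon=0.004$, the last two terms of (5.6) then add up to at most $0.009$. The two terms containing $\Delta$ add up to at most $0.004$ in strips I–III, and to at most $0.012$ in strips IV–VI. Hence $u^2\geqslant0.81\,tb$. The right-hand side of (5.7) is concave and positive at all vertices, so that

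$$u\geqslant u_0:=0.9\sqrt{t_1(1-2t_1)} .$$

On a given cell, let $\bar Q$ be the maximum of $Q$, and let $r_0$ be the minimum of $\sqrt{(b-\beta^2)/2}$. Both are attained at vertices. Since $r\geqslant\max(r_0,u_0)$, one may take

$$\nu\geqslant\frac{V_1}{6(\max(r_0,u_0)+u_0)},\qquad G\geqslant G_0+\frac{0.6\,\kappa}{(1-\kappa)^2}+\frac{a^4\sqrt{\bar Q}}{3C}.$$

For $E$ one may take the larger of the values of (B.5) at $t_1$ and $t_2$.

Minimizing $V_1r-C\sqrt P$ over $P$, with $2r^2=b-\beta^2+P$, gives

$$F\geqslant V_0\beta+\sqrt{\big(\tfrac12V_1^2-C^2\big)(b-\beta^2)}-s^2\tau^4\sqrt{\bar Q/90}-(1+\kappa^2)x+2\kappa m_0.\tag{6.1}$$

The right-hand side is concave in $(t,\beta)$, so it only needs to be evaluated at the four vertices of the cell. The results follow. The entries for $\nu,G,E,\ell$ are rounded up, and those for $F$ are rounded down.

| strip | lower edge | $\tau$ | $\kappa$ | $\nu$ | $G$ | $E$ | $10^4\ell$ | $10^4F$ |
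|---|---|---|---|---|---|---|---|---|
| I | .800, .750 | .290 | .090 | .188 | 1.35 | .031 | 4 | 10 |
| I | .774, .707 | .390 | 0 | .242 | 1.28 | .043 | 12 | 16 |
| II | .745, .690 | .330 | .110 | .199 | 1.38 | .045 | 9 | 12 |
| II | .707, .632 | .435 | .025 | .246 | 1.30 | .059 | 24 | 35 |
| III | .690, .640 | .355 | .135 | .203 | 1.41 | .058 | 16 | 18 |
| III | .632, .547 | .490 | .030 | .259 | 1.31 | .076 | 47 | 55 |
| IV | .640, .590 | .375 | .165 | .205 | 1.40 | .067 | 22 | 26 |
| IV | .580, .530 | .500 | .070 | .254 | 1.30 | .085 | 55 | 78 |
| IV | .547, .447 | .560 | .030 | .263 | 1.26 | .097 | 74 | 103 |
| V | .600, .550 | .385 | .200 | .205 | 1.42 | .074 | 27 | 39 |
| V | .530, .490 | .500 | .110 | .250 | 1.30 | .092 | 61 | 75 |
| V | .416, .386 | .600 | .050 | .277 | 1.24 | .110 | 108 | 141 |
| VI | .550, .500 | .395 | .230 | .207 | 1.43 | .079 | 32 | 44 |
| VI | .490, .460 | .510 | .140 | .251 | 1.30 | .099 | 71 | 86 |
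| VI | .386, .353 | .620 | .090 | .288 | 1.24 | .121 | 148 | 173 |

In every cell $2G\nu<1$ and $F>\ell$, which contradicts (5.8). No competitor exists, and (2.1) and the theorem are proved.

## 7 Conclusion

We have shown that the Hopf map minimizes the Faddeev–Skyrme energy on the 3-sphere exactly when $R\leqslant\sqrt2$, the endpoint included. No other configuration overtakes it before it becomes unstable. The lower bound uses nothing about the map beyond the closed 2-form $\Phi^*\omega_{S^2}$ and its helicity.

It would be of interest to identify the minimizers for $R>\sqrt2$, and in particular to decide whether they are axially symmetric.

## A Components of the hedgehog fields

For $\lambda\geqslant2$, the function $f=\cot\theta\sin\lambda\theta-\lambda\cos\lambda\theta$ solves $-f''+2f/\sin^2\theta=\lambda^2f$. A computation in geodesic polar coordinates then shows that

$$e_{\pm\lambda}=\Big[\frac{2f}{\sin^2\theta},\ \bar z\,\frac{f'\pm i\lambda f}{\sin\theta}\Big]\in\mathcal E_{\pm\lambda},\qquad\|e_{\pm\lambda}\|^2=\tfrac43\lambda^2(\lambda^2-1).$$

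The factor $\bar z$ converts the polar frame into the left-invariant one. Under conjugation by unit quaternions, the spin 1 occurs once in $\mathcal E_{\pm\lambda}$. The projection of a hedgehog field on $\mathcal E_{\pm\lambda}$ is therefore a multiple of $e_{\pm\lambda}$.

The mean over $\hat q$ of $[\varpi,w]\cdot[\varpi',w']$ is $\frac13\varpi\varpi'+\frac23\operatorname{Re}\bar ww'$. Moreover,

$$\sin\theta\,(f'+i\lambda f)=-U_{\lambda-1}+\tfrac\lambda2\big((\lambda+1)z^{\lambda-1}-(\lambda-1)z^{\lambda+1}\big).$$

For the field $V$, the Fourier coefficients of $w=\sum w_kz^k$ vanish for $k\geqslant2$, and

$$w_1=\tau,\qquad w_0=1-\tau^2-2\kappa\tau,\qquad w_{-k}=(1-\tau^2)s^2(-\tau)^{k-2}\quad(k\geqslant2).$$

Also $w=\varpi$ at $z=\pm1$. Writing $\langle V\cdot e_{\pm\lambda}\rangle=\frac43c_{\pm\lambda}$, one finds

$$c_\lambda=s^2(-\tau)^\lambda+\tfrac12\lambda(\lambda+1)w_{\lambda-2},\qquad c_{-\lambda}=s^2(-\tau)^{\lambda-2}g_\lambda,$$

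where, with $v=\tau^2$,

$$g_\lambda=v+\tfrac\lambda2(1-v)\big(\lambda+1-(\lambda-1)v\big).$$

Hence $V_0=c_2/3$, $V_1=c_3/3$ and $\|V^{(\pm\lambda)}\|^2=4c_{\pm\lambda}^2/(3\lambda^2(\lambda^2-1))$.

The ratio $g_\lambda/(\lambda(\lambda+1))$ decreases with $\lambda$. The sum in (5.1) is thus at most $s^4$ times

$$\frac{g_2^2}{27}+\frac{v\,g_3^2}{108(1-v)}+\frac{v^5}{90(1-v)}=\frac{1-v}3+\frac{4v^3}{27}-\frac{v^4}{27}+\frac{11v^5}{540(1-v)} .$$

For $v\leqslant0.6$ this does not exceed $\frac13(1-v)+\frac16v^3$, which proves (5.1).

## B The constants $G$ and $E$

### B.1 The constant $G$

Put $A=1+a^2$. Expanding $D^2$ and $D^2U_2$ in the $U_k$ and using (4.1), one has

$$\langle\rho D^2\rangle\leqslant G_1=(A^2+a^2)x+\sqrt3\,a^2t-4aAm_0,$$

$$\langle\rho D^2U_2\rangle\leqslant G_2=a^2x+2(A^2+2a^2)t-4aAm_0 .$$

By (2.3), the zonal part of $|L|^2$ is $1+\mu U_2$ with $-\frac13\leqslant\mu\leqslant\frac59$. Since $U_2\geqslant-1$, it contributes at most $\frac43\max(G_1,\frac53G_2)$ to $\langle\rho D^2|L|^2\rangle$.

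The remaining part $Y^n$ is the sum of $q_0$ times a linear function of $\mathbf q$ and of a harmonic quadratic polynomial in $\mathbf q$. For the weights given by the squares of these two terms, the means of $(q_0^2,q_0^4)$ are $(\frac38,\frac3{16})$ and $(\frac18,\frac3{80})$. Hence $\|D^2Y^n\|^2\leqslant\frac13(A^4+9a^2A^2+3a^4)$, and

$$\langle\rho D^2|L|^2\rangle\leqslant\tfrac43\max\big(G_1,\tfrac53G_2\big)+\sqrt{\tfrac76N(A^4+9a^2A^2+3a^4)}.\tag{B.1}$$

On each strip of Section 6.2 this expression is convex in $t$, and its values at the endpoints are at most $G_0$.

Finally, $\varpi^{-1}\leqslant1+2\kappa\max(q_0,0)/(1-\kappa)^2$, and $q_0D^2\leqslant2A^3/(27a)$. Also $\langle\rho|L|^2\rangle\leqslant x+t=1$. The factor $\varpi^{-1}$ thus adds at most $4A^3\kappa/(27a(1-\kappa)^2)$ to (B.1). This is at most $0.6\,\kappa/(1-\kappa)^2$ for the six values of $a$.

In Section 6.1 one has $\kappa=0$, $a\leqslant1.291\sqrt t$ and $m_0\geqslant0.942\sqrt t$. It follows that $G_1\leqslant1-0.84\,t$ and $G_2\leqslant0.34$, so that (B.1) is at most $1.44$. Since $a^4\sqrt Q/(3C)\leqslant0.03$, the value $G=1.47$ is admissible.

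### B.2 The constant $E$

One has $T\cdot n=DL\cdot n'$, where

$$n'=[1,e^{i\gamma}],\qquad\gamma=2\arg S,\qquad S=(1+\tau z)(1-\kappa\bar z)(1-az).$$

By (5.2), $\langle\rho\,T\cdot n\rangle=\langle\rho H\rangle$ with $H=DL\cdot(n'-e)$. The function $H$ is orthogonal to zonal functions, because $L$ is orthogonal to hedgehog fields.

Let $\zeta$ be the part of $\mathbf q$ orthogonal to $e$, and set

$$k=s-a+\kappa\tau a,\qquad\omega^2=\frac D{\varpi(1+\tau^2+2\tau q_0)},\qquad\delta=\frac{2(|k-\kappa|+\tau a+\kappa)}{1+\kappa(a-\tau)} .$$

Expanding $S$ in powers of $z$ gives

$$D|n'-e|=2|\zeta|\,|k-2\tau aq_0|\,\omega,\qquad|e^{i\gamma}-1|\leqslant\delta.\tag{B.2}$$

Now $n'-e=\sin\gamma\;\hat q\times e-(1-\cos\gamma)e_\perp$, and the second term has length at most $\frac12\delta|n'-e|$. Split $L=L'+L''$, where $L''$ consists of the component along $e$ and of the term that is a constant multiple of $\zeta$. There is no term proportional to $\mathbf q\times e$, since this is a hedgehog field.

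Consider a circle of rotations about $e$. On it, the terms of $L'$ turn at frequencies different from that of $n'-e$. The mean square of $L'\cdot(n'-e)$ is therefore at most half that of $|L'||n'-e|$. The field $L''$ is orthogonal to $\hat q\times e$, so $|L''\cdot(n'-e)|\leqslant\frac12\delta|L''||n'-e|$.

Apply the Cauchy–Schwarz inequality, and recall that $|L|^2$ is a positive quadratic form of trace 4. For any bounded zonal $\chi$, one obtains

$$\|\chi H\|^2\leqslant4(2+\delta^2)\max_{0\leqslant i\leqslant3}\big\langle\chi^2\omega^2(k-2\tau aq_0)^2|\zeta|^2q_i^2\big\rangle,\tag{B.3}$$

in coordinates adapted to $e$.

**The case of Section 6.1.** Here $k=0$ and $\delta=2s^2$. Take $\chi=1$. The even part of $\omega^2$ is at most $1+8s^2q_0^2/(1-s^2)^2$. With this bound, the maximum in (B.3) is at $i=0$. Since $\langle q_0^4|\zeta|^2\rangle=\frac1{32}$ and $\langle q_0^6|\zeta|^2\rangle=\frac1{64}$,

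$$\|H\|^2\leqslant(1+2s^4)\Big(\frac{1+s^2}{1-s^2}\Big)^2s^4\leqslant2.07\,s^4 .$$

Thus $|\langle\rho H\rangle|^2\leqslant\frac72t^2\|H\|^2\leqslant0.0725\,s^4$.

**The case of Section 6.2.** Since $\kappa\leqslant a$, the function $\omega$ decreases with $q_0$. Let $\omega_0$ be its value at $q_0=-\frac14$, and take $\chi=\min(1,\omega_0/\omega)$. In all the cells $2k^2\leqslant\tau^2a^2$, so the maximum is again at $i=0$. Then (B.3) gives

$$\|\chi H\|^2\leqslant c^2:=(2+\delta^2)\,\omega_0^2\Big(\frac{k^2}3+\frac{\tau^2a^2}2\Big).\tag{B.4}$$

For $q_0\leqslant-\frac14$, bound $\varpi$ below by its value at $-\frac14$. The resulting majorant of $\omega$ is convex there, and at $q_0=-1$ it equals

$$\omega_1=\frac{1+a}{(1-\tau)\sqrt{1+\kappa^2+\kappa/2}} .$$

Hence $(1-\chi)\omega\leqslant\frac43(\omega_1-\omega_0)\psi$. By (B.2) and (2.3), $|(1-\chi)H|\leqslant\Gamma\psi$, where

$$\Gamma=\max\big(\Gamma_0,\ 4.355\,(\omega_1-\omega_0)(|k|+\tau a)\big).$$

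Using (5.3) and $\|\rho^z\|_*^2+\|\rho^n\|_*^2\leqslant t^2$, one concludes that

$$|\langle\rho H\rangle|\leqslant c\,\|\rho^n\|+\Gamma\langle\rho\psi\rangle\leqslant t\sqrt{\tfrac72c^2+(0.1981\,\Gamma)^2}-\Gamma\eta.\tag{B.5}$$

The right-hand side is convex in $t$ on each strip.

## References

1. Auckly D., Kapitanski L., The Pontrjagin–Hopf invariants for Sobolev maps, *Commun. Contemp. Math.* **12** (2010), 121–181.
2. Freedman M.H., He Z.-X., Divergence-free fields: energy and asymptotic crossing number, *Ann. of Math.* **134** (1991), 189–229.
3. Guerra A., Lamy X., Zemas K., Global minimality of the Hopf map in the Faddeev–Skyrme model with large coupling constant, arXiv:2507.10686.
4. Hijazi O., Montiel S., A holographic principle for the existence of parallel spinor fields and an inequality of Shi–Tam type, *Asian J. Math.* **18** (2014), 489–506.
5. Hijazi O., Montiel S., Zhang X., Conformal lower bounds for the Dirac operator of embedded hypersurfaces, *Asian J. Math.* **6** (2002), 23–36.
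6. Isobe T., On a minimizing property of the Hopf soliton in the Faddeev–Skyrme model, *Rev. Math. Phys.* **20** (2008), 765–786.
7. Lieb E.H., Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities, *Ann. of Math.* **118** (1983), 349–374.
8. Raulot S., Savo A., A Reilly formula and eigenvalue estimates for differential forms, *J. Geom. Anal.* **21** (2011), 620–640.
9. Rivière T., Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$, *Comm. Anal. Geom.* **6** (1998), 427–483.
10. Seaman W., Harmonic two-forms in four dimensions, *Proc. Amer. Math. Soc.* **112** (1991), 545–548.
11. Speight J.M., Svensson M., On the strong coupling limit of the Faddeev–Hopf model, *Comm. Math. Phys.* **272** (2007), 751–773.
12. Speight J.M., Svensson M., Some global minimizers of a symplectic Dirichlet energy, *Q. J. Math.* **62** (2011), 737–745.
13. Wang G., Zhang M., The sharp curl-Sobolev inequality, arXiv:2607.23827.
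14. Ward R.S., Hopf solitons on $S^3$ and $\mathbb R^3$, *Nonlinearity* **12** (1999), 241–246.
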